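\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}

\title[Convex ancient solutions of the $H^\alpha$-flow]{Noncollapsing and classification of convex ancient solutions of the $H^\alpha$-flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $\alpha>1$, we prove that a smooth convex ancient solution of the $H^\alpha$-flow in $\R^{n+1}$ with $H>0$ sweeps out the whole space and is noncollapsed. For $1<\alpha<(3+\sqrt5)/2$ we classify these solutions in all dimensions, with no assumption on compactness, symmetry, curvature or asymptotics. Up to Euclidean factors they are spheres, ancient ovals and translators. The nonspherical ones are parametrized by a nonnegative quadratic form and a vector in its kernel. In $\R^3$ the classification holds for $1<\alpha\le5$, and for all $\alpha>1$ in the noncompact case. The proof combines a waiting-time barrier, Aleksandrov reflection, an entropy weighted by the Harnack quantity, and a uniqueness theorem for convex arrival times.
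\end{abstract}

\maketitle

\section{Introduction}

Ancient solutions are the models for singularities of a curvature flow, and a basic problem is to list the convex ones. For mean curvature flow, X.-J.~Wang \cite{Wang} showed that they either sweep out the whole space or lie in a slab. Examples in slabs include the pancakes of Bourni--Langford--Tinaglia \cite{BLT}. Noncollapsed solutions in $\R^3$ were classified by Brendle--Choi \cite{BC} and Angenent--Daskalopoulos--\v Se\v sum \cite{ADS}. After work in $\R^4$ by Choi--Haslhofer--Hershkovits \cite{CHH} and others, Bamler--Lai \cite{BL} classified asymptotically cylindrical flows in all dimensions.

Much less is known for speeds of degree greater than one. Schulze \cite{S05} proved that closed strictly convex hypersurfaces moving by $H^\alpha$ contract to points. The points are round for curves \cite{A03}, for surfaces when $1\le\alpha\le5$ (Schulze--Schn\"urer \cite{S06}), and under initial pinching \cite{S06,AM}. Luo--Wei--Zhang--Zhou \cite{LWZZ} recently removed the pinching assumption for the $\sigma_k$-flow by means of a scale-invariant entropy. Spheres are not the only closed ancient solutions in high degree: Risa--Sinestrari \cite{RS} constructed rotationally symmetric ovals. In this paper we determine all convex ancient solutions of the $H^\alpha$-flow for a range of exponents which does not depend on the dimension.

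\subsection{Main results}

Fix $\alpha>1$ and put $d=\alpha+1$ and $\delta=1-1/\alpha$. A \emph{convex ancient solution} is a smooth family $M_t$, $t\in(-\infty,T)$, of boundaries of convex sets in $\R^{n+1}$, with $H>0$ and
\[
 \partial_tX=-H^\alpha\nu .
\]
We describe it by its \emph{arrival function} $U$, defined by $M_t=\{U=-t\}$ and extended inwards by the level set flow. Where $DU\ne0$,
\begin{equation}\label{eq:U}
 \M U:=\Delta U-\frac{D^2U(DU,DU)}{|DU|^2}=|DU|^\delta .
\end{equation}
The equation is invariant under the scaling $U_R(x)=R^{-d}U(Rx)$.

\begin{theorem}\label{thm:nc}
Let $\alpha>1$ and $n\ge1$. The arrival function of a convex ancient solution is convex, is defined on all of $\R^{n+1}$, and satisfies
\begin{equation}\label{eq:growth}
 U(x)-U(x_0)\le C\bigl(|x-x_0|^d+|DU(x_0)|^{d/\alpha}\bigr).
\end{equation}
Each point of $M_t$ is touched from inside by a ball of radius $c/H$. The constants $c,C>0$ depend only on $n$ and $\alpha$.
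\end{theorem}

The grim reaper shows that this fails for $\alpha=1$.

For $j+m=n$ and $m\ge1$, write $x=(y,z)\in\R^j\times\R^{m+1}$ and $r=|z|$. Given a symmetric bilinear form $Q$ on $\R^j$, set
\[
 \Gamma=\frac{r^d}{d\,m^\alpha},\qquad
 q_Q=\frac12Q(y,y)-\frac{\alpha\operatorname{tr}Q}{2m}\,r^2 .
\]
The function $\Gamma$ describes the shrinking cylinder $\R^j\times\mathbb S^m$. Let $\mathcal C_j$ be the set of its rotations.

\begin{theorem}\label{thm:cyl}
Let $\alpha>1$ and $1\le j\le n-1$. Suppose that the arrival function of a convex ancient solution satisfies $U_R\to\mathcal C_j$ locally uniformly as $R\to\infty$. After a rigid motion, there are $Q\ge0$, $b\in\ker Q$ and $\eta>0$ such that
\begin{gather}
 U=\Gamma+q_Q+O(|x|^{2-\eta})\qquad(|x|\to\infty),\label{eq:asy}\\
 U(x+v)=U(x)+b\cdot v\qquad(v\in\ker Q).\label{eq:split}
\end{gather}
Every such pair $(Q,b)$ is attained by an $O(m+1)$-invariant solution $U_{Q,b}$. Any solution with the same pair agrees with $U_{Q,b}$ up to translations in space and time.
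\end{theorem}

\begin{theorem}\label{thm:main}
A convex ancient solution is a shrinking sphere or one of the solutions $U_{Q,b}$, up to rigid motion and time translation, in each of the following cases:
\begin{enumerate}
\item $n\ge1$ and $1<\alpha<(3+\sqrt5)/2$;
\item $n=2$ and $1<\alpha\le5$;
\item the solution is noncompact, and either $n=2$, $\alpha>1$, or $n=3$, $1<\alpha\le5$;
\item $\alpha>1$, and all smooth closed strictly convex hypersurfaces of dimension at most $n$ contract to round points under the $H^\alpha$-flow.
\end{enumerate}
\end{theorem}

Thus a nonspherical solution which contains no line is of one of two kinds. If $Q>0$, it is a closed ancient oval. If $\ker Q$ is spanned by $b\ne0$, it is a translator. For each $j$, both families have $j-1$ parameters up to similarity. In $\R^3$ the list consists of the sphere, the cylinder, the bowl and one oval.

We do not prove round-point convergence for all $\alpha>1$. By (4), that open problem is the only obstacle to the classification for the remaining exponents.

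\subsection{Discussion of the proof}

\emph{Noncollapsing.} As in \cite{Wang}, a solution which is thin at one scale lies in a slab. For $\alpha>1$ there is a waiting-time barrier, of the kind familiar from the porous medium equation. It forces the sides of such a solution to be stationary, contrary to $H>0$. Aleksandrov reflection \cite{CG} then gives \eqref{eq:growth}.

\medskip\noindent
\emph{The blow-down.} A maximum principle at the singular set shows that each blow-down is the product of a Euclidean space and a closed ancient solution. To show that the closed factor becomes round, we use a scale-invariant integral modelled on the entropy of \cite{LWZZ}. We insert a negative power of Andrews' Harnack quantity \cite{A94}, which cancels the time derivative of the speed.

\medskip\noindent
\emph{Uniqueness.} Our parametrization by $(Q,b)$ follows the one in \cite{BL} for $\alpha=1$. In that case the quadratic modes are neutral. Here they have degree $2<d$, so compactness and iteration arguments of Campanato type apply. At the tips we use a dilation of the solution itself as a barrier.

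Section~\ref{s:pre} contains preliminaries, and Section~\ref{s:nc} proves Theorem~\ref{thm:nc}. Section~\ref{s:ent} reduces Theorem~\ref{thm:main} to Theorem~\ref{thm:cyl}, which is proved in Sections~\ref{s:asy} and~\ref{s:uniq}.

\section{Preliminaries}\label{s:pre}

\subsection{Arrival times}

For a smooth strictly convex body $K$, let $t_K(x)$ be the time at which the flow from $\partial K$ reaches $x$. The Harnack inequality \cite{A94} says that $t^{\alpha/d}H^\alpha$ is nondecreasing at fixed normal. Hence $t_K^{1/d}$ is concave.

For any closed convex set $K$ with interior, define $t_K$ on $\operatorname{int}K$ as the supremum of $t_{K'}$ over smooth strictly convex bodies $K'\subset K$. Extend it to $\partial K$ by upper limits. Then $t_K^{1/d}$ is concave or identically infinite, and $t_{\lambda K}(\lambda x)=\lambda^dt_K(x)$. Comparison with spheres shows that a finite $t_K$ is not constant on any open set.

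We use the comparison theorem for level set flow \cite{IS}, \cite[Chapters 3 and 5]{Giga}. It says that a closed subsolution which, near the initial time, has positive distance from the complement of an open supersolution stays inside that supersolution. The sets need not be bounded.

\begin{lemma}\label{lem:ls}
A smooth convex flow starting from $\partial K$ has arrival time $t_K$. Moreover, $t_{K\times\R}=t_K$, and $t_{\{t_K\ge\tau\}}=t_K-\tau$ for $\tau<\sup t_K$. If $K_i\to K$ locally and $K$ has interior, then $t_{K_i}\to t_K$ in $\operatorname{int}K$, and $\limsup t_{K_i}(x_i)\le t_K(x)$ whenever $x_i\to x\in K$.
\end{lemma}

\begin{proof}
The lower bounds follow by comparison with compact flows. For the upper bounds, put the origin in $\operatorname{int}K$. For $\lambda>1$, the set $\lambda K$ contains a uniform neighbourhood of $K$, and the interiors of $\{t_{\lambda K}>t\}$ form a supersolution. Smooth flows, their products with $\R$, and their upper limits are subsolutions. Compare and let $\lambda\downarrow1$.
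\end{proof}

Consequently the arrival function of a convex ancient solution has closed sublevel sets $K_s=\{U\le s\}$, and
\begin{equation}\label{eq:class}
 s-U=t_{K_s}\quad\text{in }\operatorname{int}K_s .
\end{equation}
Since $(s-U)^{1/d}$ is concave for all large $s$, the function $U$ is convex. From now on, a \emph{solution} is a convex function on an open convex set, with closed sublevel sets, which satisfies \eqref{eq:class}. By Lemma~\ref{lem:ls}, entire solutions are closed under locally uniform limits.

Let $U=\tau-t_K$. Away from its minimum set, the level sets are locally Lipschitz graphs. By concavity of $t_K^{1/d}$, their speed is bounded above and below. They therefore solve a uniformly parabolic equation which is convex in the Hessian, and are smooth with interior estimates \cite{LW}. In particular, locally uniform convergence is smooth away from the minimum set of the limit. Also, $U$ satisfies \eqref{eq:U} in the viscosity sense for test functions with nonzero gradient.

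\subsection{Two barriers}

\begin{lemma}\label{lem:wedge}
Suppose that $K$ lies in two half-spaces whose boundaries are within distance $D$ of $x\in K$ and whose normals make an angle in $[\pi/4,3\pi/4]$. Then $t_K(x)\le CD^d$.
\end{lemma}

\begin{proof}
The edge of a wedge is touched from outside by a hypersurface with $H>0$, so its arrival time is zero. By Lemma~\ref{lem:ls}, the arrival time is at most one within a fixed distance of the edge, uniformly for the stated angles. Now rescale.
\end{proof}

\begin{lemma}\label{lem:sub}
Let $V(z)$ be a solution with $|DV|\ge cV^{\alpha/d}$ on $\{0<V\le s_0\}$, and put $G=V(z)-\gamma|y|^2$. If $\gamma s_*^{(2-d)/d}$ is small, there is a function $\Phi(s)\le s$ on $(s_*,s_0]$ such that $\Phi(G)$ is a strict subsolution of \eqref{eq:U} on $\{G>s_*,\ V\le s_0\}$, with $\Phi(s)\to-\infty$ as $s\downarrow s_*$ and
\[
 \Phi(s)\ge s-s_*-C\gamma s_0^{2/d}\qquad(s\ge2s_*).
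\]
\end{lemma}

\begin{proof}
Convexity of $V$ gives $\M G\ge|DV|^\delta-C\gamma$. Where $G>0$ we have $|DG|^2\le|DV|^2+4\gamma V$. Hence $\M G\ge(1-k(G))|DG|^\delta$ with $k(s)=C\gamma s^{(2-d)/d}$. Since $\M\Phi(G)=\Phi'\M G$, it suffices that $\Phi'>(1-k)^{-\alpha}$. Integrate downwards from $s_0$ and subtract a small multiple of $(s-s_*)^{-1}$.
\end{proof}

\section{Noncollapsing}\label{s:nc}

In this section $U$ is a solution with $U(0)=0$, and $\ell=\ell(s)=s^{1/d}$.

\begin{lemma}\label{lem:thin}
There is $\epsilon=\epsilon(n,\alpha)>0$ such that, for every $s>0$, the chord of $K_s$ through $0$ and a nearest boundary point has length at least $\epsilon\ell$.
\end{lemma}

\begin{proof}
Suppose that this fails at $s_0$. Call the direction of the chord vertical, and let $y\in\R^n$ be the horizontal variable. Let $a(s)$ be the length of the vertical chord of $K_s$ through $0$. Convexity of $U$ gives $a(2s)\le2a(s)$. Let $P_s^\pm$ be the affine functions describing the tangent planes at its endpoints.

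\medskip\noindent\emph{Step 1. The solution lies in a slab.}
Assume that $a/\ell$ is small and $|DP_s^+|\le1$. By Lemma~\ref{lem:wedge}, the projection of $K_s$ contains $B_{c\ell}$. Over this ball, $K_s$ lies between graphs $g^-\le g^+$. The thickness is concave and nonnegative, so its tangent plane at $0$ is at most $2a$ on the ball. Thus $|g^\pm-P_s^\pm|\le2a$, and by convexity
\begin{equation}\label{eq:flat}
 |g^\pm-P^\pm_s|\le Ca|y|/\ell .
\end{equation}
Since the sets are nested, the slopes of $P^\pm$ change by at most $Ca/\ell$ on $[s,2s]$.

If $P$ is affine, the convex function $u=P-g^+(\cdot,s')$ satisfies $-\partial_{s'}u\le(\Delta u)^\alpha$. Put $k=2\alpha/(\alpha-1)$. For small $c_1>0$ and any constant $e$, the function
\begin{equation}\label{eq:wait}
 e+c_1|y|^k(s')^{-1/(\alpha-1)}
\end{equation}
satisfies the opposite inequality, because $\alpha(k-2)=k$.

Take $P=P^+_{2s}$ and compare on $B_{c\ell}\times[s,2s]$. On the lateral boundary, $u\le Ca$ while \eqref{eq:wait} is at least $c\ell$. By \eqref{eq:flat}, the initial inequality at $s'=2s$ holds with $e=Ca(a/\ell)^{1/(k-1)}$. Treating $g^-$ in the same way, we obtain
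\[
 a(2s)\le a(s)\bigl(1+C(a/\ell)^{1/(k-1)}\bigr).
\]
For small $\epsilon$, the ratio $a/\ell$ therefore decays geometrically along $2^is_0$, and the total change of slope is $O(\epsilon)$. The assumptions persist and $a$ is bounded. Hence $\bigcup_sK_s$ is a slab.

\medskip\noindent\emph{Step 2. The sides are stationary.}
Let $P$ be the top of the slab. Then $0<u\le C$ on $B_{c\ell(s')}$, and $u(0,s')\to0$ as $s'\to\infty$. Convexity gives $u(y,S)\le u(0,S)+C|y|/\ell(S)$. Fix a large $s_1$ and compare with \eqref{eq:wait} on $\{|y|\le c\ell(s'),\ s_1\le s'\le S\}$. We may take $e=u(0,S)+C\ell(S)^{-1/(k-1)}$. Letting $S\to\infty$ gives $u(0,s_1)=0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:refl}
If $K$ is closed and convex with interior, and $t_K\le1$, then $t_K<1$ on $\partial K$.
\end{lemma}

\begin{proof}
Take a counterexample of least dimension, with $0\in\partial K$ and $t_K(0)=1$. The dimension is at least two, since intervals do not move. Let $\nu$ be an outer normal at $0$. If $K$ had a recession direction $v\perp\nu$, the closure of $K+\R v$ would be a counterexample by Lemma~\ref{lem:ls}, and so would its cross-section. Hence $K\cap\nu^\perp$ is compact.

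Exhaust $K$ by smooth strictly convex bodies $K_i$. The sets $K_i'=\{t_{K_i}\ge1/2\}$ converge to a set $K'$ containing $0$. Some fixed point survives until time $3/4$. Concavity of $t_{K_i}^{1/d}$ therefore bounds the speed, and hence the curvature, of $\partial K_i'$ on compact sets. Thus $\partial K'$ is $C^1$, the normals converge, and the normal equals $\nu$ on the compact face $K'\cap\nu^\perp$.

Fix a small $\mu_0>0$. For $(\mu,\nu')$ near $(\mu_0,\nu)$ and large $i$, the reflection of the cap $K_i'\cap\{x\cdot\nu'\ge-\mu\}$ in its base lies in $K_i'$. The flow preserves this property \cite{CG}. So the arrival time at a point of the cap is at most that at its mirror image. In the limit, $t_K(-2\mu\nu')\ge1$. Then $t_K=1$ on an open set, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nc}]
Let $p$ be a subgradient at $0$. We claim that $B_{c\ell}\subset K_s$ whenever $s>C|p|^{d/\alpha}$. Otherwise, scaling gives solutions $U_i$ with $U_i(0)=0$, $p_i\to0$ and $\operatorname{dist}(0,\{U_i=1\})\to0$. We may take the nearest points to be vertically above $0$, and assume that $\{U_i\le1\}\to K$.

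By Lemma~\ref{lem:thin}, $K$ contains a vertical segment. If $K$ had no interior, it would lie in a vertical hyperplane. The sets $\{U_i\le1\}$ would have supporting planes converging to it, contrary to Lemma~\ref{lem:wedge}. So Lemma~\ref{lem:ls} applies. Since $U_i\ge p_i\cdot x$, it gives $t_K\le1=t_K(0)$. This contradicts Lemma~\ref{lem:refl}.

The claim shows that $U$ is entire and differentiable on its minimum set, and proves \eqref{eq:growth}. The solutions with $U(0)=0$ and $|DU(0)|=1$ thus form a compact set, in which convergence is smooth near $0$. Since $H=|DU|^{-1/\alpha}$, scaling gives the interior ball.
\end{proof}

\section{A monotone entropy and the blow-down}\label{s:ent}

Let $\cS_n$ be the set of solutions on $\R^{n+1}$ with $V\ge V(0)=0$. By \eqref{eq:growth}, it is compact and its members satisfy $V\le C|x|^d$. It contains every limit of $U_R$ as $R\to\infty$.

Call $V\in\cS_n$ \emph{closed} if its sublevel sets are bounded. Its positive level sets are then strictly convex, by the strong maximum principle for the least principal curvature, and they contract to $0$. We consider the property
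\begin{equation}\tag{$\mathrm R_m$}
 \text{for every closed }V\in\cS_m,\ V_R\text{ converges to the shrinking sphere as }R\to0.
\end{equation}
It follows from round-point convergence in dimension $m$. So $(\mathrm R_1)$ holds for all $\alpha>1$ by \cite{A03}, and $(\mathrm R_2)$ holds for $\alpha\le5$ by \cite{S06}.

\subsection{Splitting}

\begin{lemma}\label{lem:split}
Assume $(\mathrm R_m)$ for all $m<n$. After a rotation, every $V\in\cS_n$ has the form $V(y,z)=\widetilde V(z)$ with $\widetilde V$ closed.
\end{lemma}

\begin{proof}
We use induction on $n$, noting that $\cS_0$ is empty. If $V$ is not closed, it is nonincreasing in some direction $v$. The limit $V_\infty=\lim_{t\to\infty}V(\cdot+tv)\le V$ belongs to $\cS_n$ and is independent of $v$. By induction, $V_\infty=\widetilde V(z)$ with $\widetilde V$ closed. By $(\mathrm R_m)$, near $0$ we have $\widetilde V\asymp|z|^d$ and $|D\widetilde V|\ge c|z|^\alpha$. It suffices to show that $V$ is independent of $v$.

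If it is not, no sublevel set of $V$ contains a line in that direction. The strong maximum principle then gives $V>\widetilde V$ where $\widetilde V>0$. Fix small $s_0,\tau>0$. For small $\gamma$ we have $V\ge\widetilde V+3\gamma$ on $\{\widetilde V=s_0,\ |y|\le2\}$. Apply Lemma~\ref{lem:sub} with $s_*=\tau\gamma$. By comparison,
\[
 V\ge3\gamma+\Phi(\widetilde V-\gamma|y|^2)
 \quad\text{on }\{\widetilde V\le s_0,\ |y|\le2,\ \widetilde V-\gamma|y|^2>s_*\}.
\]
At a point $(0,z)$ with $\widetilde V(z)=2\tau\gamma$, this gives $\gamma\le V\le C|z|^d\le C\tau\gamma$. That is false for small $\tau$.
\end{proof}

\subsection{The entropy and its monotonicity}

Consider a closed strictly convex ancient solution, with second fundamental form $h$. Write $F=H^\alpha$, $\phi=\nabla\log F$ and $\varepsilon=1/\alpha$. The derivative of $\log F$ at fixed normal is
\[
 \zeta=\partial_t\log F-Fh^{-1}(\phi,\phi).
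\]
It is nonnegative by the Harnack inequality. Put $a=\alpha F/H$ and $\cP=\partial_t-a\Delta-2a\langle\phi,\nabla\,\cdot\,\rangle$. The Harnack computation \cite{A94} gives
\begin{equation}\label{eq:zeta}
 \cP\zeta\ge(1+\varepsilon)\zeta^2 .
\end{equation}
Indeed, one differentiates the support function equation twice in time and uses that $1/H$ is concave in the principal radii. At a spatial minimum of $F$ we have $\zeta\ge a|h|^2>0$. Hence $\zeta>0$ everywhere by the strong maximum principle. Define the scale-invariant integral
\[
 \mathcal E=\int_{M_t}F\,w^{1/(\alpha-1)}\zeta^{-(\alpha-1)/(\alpha+1)}\,d\mu,
 \qquad w=\frac{F^{n-1}H}{\det h}.
\]

\begin{proposition}\label{prop:ent}
If $n\ge2$ and $1<\alpha<(3+\sqrt5)/2$, then $d\mathcal E/dt\le0$, with equality only for spheres.
\end{proposition}

\begin{proof}
We use $\partial_tH=\Delta F+|h|^2F$ and $\partial_td\mu=-FH\,d\mu$. Integration by parts gives, for any positive function $g$,
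\begin{equation}\label{eq:transport}
 \frac d{dt}\int gF\,d\mu=\int gF\Bigl[\frac{\cP g}g+\delta\zeta
 -F\Bigl(H-\frac{|h|^2}H\Bigr)+\delta F\Bigl(h^{-1}(\phi,\phi)-\frac{|\phi|^2}H\Bigr)\Bigr]d\mu .
\end{equation}
The shape operator satisfies $(\partial_t-a\Delta)h=\delta F\phi\otimes\phi+a|h|^2h-(\alpha-1)Fh^2$. Hence
\begin{align*}
 \cP\log w={}&(\alpha-1)F\Bigl(H-\frac{|h|^2}H\Bigr)-\delta Fh^{-1}(\phi,\phi)\\
 &-a\Bigl[\sum_{i,k,l}\frac{(\nabla_ih_{kl})^2}{\kappa_k\kappa_l}
 -2\langle\phi,\nabla\log\det h\rangle+(n-\delta)|\phi|^2\Bigr].
\end{align*}
Take $g=w^{1/(\alpha-1)}\zeta^{-(\alpha-1)/(\alpha+1)}$. We have $\cP g/g\le\cP\log g$, and \eqref{eq:zeta} gives $\cP\log\zeta\ge(1+\varepsilon)\zeta$. The second and third terms of \eqref{eq:transport} are therefore cancelled.

For fixed $i$, put $\xi_l=\nabla_ih_{ll}/\kappa_l$, $t_l=\kappa_l/\kappa_i$ and $T=\sum_{l\ne i}t_l$. Use the Codazzi equation and discard the terms with three distinct indices. This gives
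\[
 \frac{d\mathcal E}{dt}\le-\frac1\delta\int\frac{gF^2}H\sum_iI_i\,d\mu,
\]
where
\[
 I_i=\sum_l(\phi_i-\xi_l)^2+2\sum_{l\ne i}t_l\xi_l^2+\bigl(\delta(\varepsilon-\delta)T-\delta^2\bigr)\phi_i^2 .
\]
Clearly $I_i\ge0$ if $\phi_i=0$. Otherwise normalize $\phi_i=1$, and set $A=\sum_{l\ne i}t_l(\xi_l-\varepsilon)$. Since $\nabla H=\varepsilon H\phi$, we have $\xi_i=\varepsilon-A$, so
\[
 I_i=A^2+2(1+\varepsilon)A+(3\varepsilon-1)T+\sum_{l\ne i}\bigl[(1-\xi_l)^2+2t_l(\xi_l-\varepsilon)^2\bigr].
\]
This is positive if $A\ge0$, because $\varepsilon>1/3$. If $A<0$, then $\xi_l-\varepsilon\le A/T$ for some $l\ne i$. The last sum is then at least $(\delta-A/T)^2+2A^2/T$. Minimizing over $A$ gives
\[
 I_i\ge\frac T{(1+T)^2}\bigl[(3\varepsilon-1)T^2-2\delta T+3-\varepsilon\bigr].
\]
The bracket is positive when $\varepsilon^2-3\varepsilon+1<0$, which is our assumption. Thus equality forces $\nabla H=0$, and $M_t$ is a sphere.
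\end{proof}

\begin{proposition}\label{prop:R}
If $1<\alpha<(3+\sqrt5)/2$, then $(\mathrm R_n)$ holds for every $n$.
\end{proposition}

\begin{proof}
We use induction, starting from $(\mathrm R_1)$. Let $V\in\cS_n$ be closed, and let $V'$ be a limit of $V_{R_i}$ with $R_i\to0$. If $V'$ is not closed, it splits off a line by Lemma~\ref{lem:split}. On a fixed piece of $\{V_{R_i}=1\}$ we then have $\det h\to0$, $F\asymp1$ and $\zeta\le\partial_t\log F\le C$. So $\mathcal E\to\infty$, contrary to Proposition~\ref{prop:ent}. Hence $V'$ is closed. By monotonicity and smooth convergence its entropy is constant, so it is the sphere.
\end{proof}

\subsection{The blow-down}

\begin{proposition}\label{prop:bd}
Let $U$ be a solution. Assume $(\mathrm R_m)$ for $m\le n$, or only for $m<n$ if the sublevel sets are unbounded. Then $U$ describes a shrinking sphere, or $U_R\to\mathcal C_j$ as $R\to\infty$ for some $1\le j\le n-1$.
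\end{proposition}

\begin{proof}
We first note a rigidity property: \emph{a solution whose rescalings converge to the sphere along a sequence $R_i\to\infty$ is a sphere.} For $n\ge2$, this holds because $|h^\circ|^2<\epsilon H^2$ is preserved for every small $\epsilon$ \cite[Theorem 5.1]{AM}. For curves, the isoperimetric ratio is nonincreasing, by H\"older's inequality and Gage's inequality $\int\kappa^2ds\ge\pi\,\mathrm{Length}/\mathrm{Area}$ \cite{Gage}.

Let $\mathcal B\subset\cS_n$ be the set of limits of $U_R$ as $R\to\infty$. It is compact and scale invariant. If $U$ has unbounded sublevel sets, no member of $\mathcal B$ is closed. Let $j$ be the least dimension of the Euclidean factor in Lemma~\ref{lem:split} among members of $\mathcal B$. By $(\mathrm R_{n-j})$, $\mathcal B$ meets $\mathcal C_j$. If $j=0$, rigidity finishes the proof.

Let $j\ge1$, and metrize locally uniform convergence. Members of $\mathcal B$ within a small distance $\epsilon$ of $\mathcal C_j$ have exactly $j$ flat directions. Suppose that $f(R)=\operatorname{dist}(U_R,\mathcal C_j)$ does not tend to zero. For small $\epsilon$ there are $R_i<R_i'$ tending to infinity, with $f(R_i)=\epsilon$, $f\le\epsilon$ on $[R_i,R_i']$, and $f(R_i')\to0$. Necessarily $R_i'/R_i\to\infty$.

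A limit $V$ of $U_{R_i}$ has distance $\epsilon$ from $\mathcal C_j$. Any blow-down $V'$ of $V$ lies in $\mathcal B$, within $\epsilon$ of $\mathcal C_j$. By $(\mathrm R_{n-j})$, $V'_R\to\mathcal C_j$ as $R\to0$. So some blow-down of $V$ lies in $\mathcal C_j$. Rigidity, applied to the closed factor of $V$, gives $V\in\mathcal C_j$. This is a contradiction.
\end{proof}

\section{Asymptotics near a cylinder}\label{s:asy}

From now on $\alpha>1$ is arbitrary and $j,m\ge1$.

\subsection{The linearized equation}

Write $z=r\omega$. The linearization of \eqref{eq:U} at $\Gamma$ is
\[
 L=\Delta_y+r^{-2}\Delta_\omega+\frac m{\alpha r}\partial_r .
\]
It is parabolic, with time variable $\theta=-\alpha r^2/(2m)$. Put $\mu_2=2\alpha(m+1)/m$, so that $\mu_2>d$.

\begin{lemma}\label{lem:lin}
If $Lv=0$ and $|v|\le1$ in $B_2\cap\{r>0\}$, then in $B_1$
\[
 v=w_0(y,\theta)+r^{\alpha-1}z\cdot w_1(y,\theta)+O(r^{\mu_2}).
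\]
Here $w_0$ and $w_1$ solve the heat equation, with uniform derivative bounds up to $\theta=0$.
\end{lemma}

\begin{proof}
Expand in spherical harmonics. Degrees zero and one give $w_0$ and $w_1$. The $L^2(\mathbb S^m)$-norm of the remainder, divided by $r^{\mu_2}$, is subcaloric. These functions grow at most polynomially in $1/|\theta|$. They are thus bounded away from the lateral boundary, by the Gaussian decay of its Poisson kernel. Interior estimates finish the proof.
\end{proof}

Thus $v$ has a Taylor expansion into homogeneous solutions of degree less than $\mu_2$. By scaling, an entire solution with growth of order less than $\mu_2$ is a finite sum of these. The solutions of degree at most $d$ are spanned by caloric polynomials in $(y,\theta)$ and by
\[
 \mathcal T=\operatorname{span}\{1,\ r^{\alpha-1}z_k,\ r^{\alpha-1}z_ky_l\}.
\]
The space $\mathcal T$ is tangent at $\Gamma$ to the family $\mathcal F$ of functions obtained from $\Gamma$ by rigid motions and addition of constants.

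\subsection{An estimate on the axis}

Let $Z=\{r\le1,\ |y|\le\Lambda\}$, where $\Lambda$ is large.

\begin{lemma}\label{lem:axis}
Let $U=\mathrm{const}-t_K$, let $e,M>0$, and put $E=\Lambda^{-1/2}\min\{M,1\}$.
\begin{enumerate}
\item Suppose that $U-\Gamma\le e+M$ on $K\cap Z$, and $U-\Gamma\le e$ on the part of $\partial(K\cap Z)$ where $|y|<\Lambda$. Then $U-\Gamma\le e+CE$ on $K\cap Z\cap\{y=0\}$.
\item Suppose that $Z\subset K$ and $e$ is small. If $|U-\Gamma|\le e+M$ on $Z$, and $|U-\Gamma|\le e$ on $Z\cap\{r=1\}$, then $|U-\Gamma|\le C(e+E)$ on $Z\cap\{y=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since sublevel sets are convex, $U\le e+\Gamma(1)$. So we may assume $M\le1$. Put $\tau=\Lambda^{-1/2}$, $\gamma=M/\Lambda^2$ and $s_*=2\tau M$. Define $r_1$ by $\Gamma(r_1)=\tau M$. Let $\chi$ increase smoothly from a small constant on $[0,1]$ to $1$ on $[2,\infty)$. Let $\psi(0)=0$ and $\psi'=\chi(r/r_1)\Gamma'$, and put $G=\psi(r)+\gamma|y|^2$. Then $|\psi-\Gamma|\le C\tau M$, and
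\[
 \M G\le\frac{m\psi'}r+\psi''\frac{4\gamma^2|y|^2}{|DG|^2}+2j\gamma .
\]

Consider a point of $Z$ with $G=s\ge s_*$. If $r\ge r_1$, then $m\psi'/r\le(\psi')^\delta$ and $r^d\ge c\tau s$. If $r\le r_1$, the first two terms sum to at most $(\psi')^\delta$, because $\chi$ is small. In that case also $|DG|^2\ge\gamma s$ and $s\le2M$. Hence $\M G\le(1+k(G))|DG|^\delta$, where
\[
 k(s)=C\tau^{-2}\gamma s^{(2-d)/d}+C\gamma(\gamma s)^{-\delta/2}\mathbf 1_{\{s\le2M\}},
 \qquad \int_0^2k\,ds\le\frac{CM}\Lambda .
\]
Choose a smooth $\Phi$ which is constant on $[0,s_*]$, with $0<\Phi'<(1+k)^{-\alpha}$ on $(s_*,2]$ and $|\Phi(s)-s|\le C\tau M$. Then $\Phi(G)$ is a strict supersolution where $G>s_*$.

The maximum of $U-\Phi(G)$ is attained on the boundary. Indeed, an interior maximum must lie in $\{G\le s_*\}$, and is then a minimum point of $U$. That would make $U$ constant on an open set. This proves (1).

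(2) Replace $M$ by $\min\{M,1\}$ in the definitions above, and apply Lemma~\ref{lem:sub} to $\Gamma$. If $M\ge1$, the domain of that barrier does not reach $\{|y|=\Lambda\}$. We obtain $U\ge\Gamma-e-CE$ on $\{y=0,\ \Gamma\ge2s_*\}$. Together with (1), concavity of $t_K^{1/d}$ along radial segments extends the estimate to smaller $r$.
\end{proof}

The lemma has the following consequence. Suppose that $\epsilon_i\to0$ and that $(U_i-\Gamma)/\epsilon_i$ is locally bounded. A subsequence converges smoothly off the axis to a solution of $Lv=0$, which is continuous up to the axis by Lemma~\ref{lem:lin}. \emph{The convergence is locally uniform across the axis.} To see this, apply (2) to $U_i-\epsilon_iv(y_0,0)$ around $(y_0,0)$, at a small scale $\rho$, with $\Lambda=\rho^{-1/2}$.

\subsection{The quadratic expansion}

\begin{lemma}\label{lem:rough}
Suppose that $U_R\to\mathcal C_j$. After a rigid motion, $U-\Gamma=O(|x|^\beta)$ for every $\beta>2$.
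\end{lemma}

\begin{proof}
Let $2<\beta<d$, and let $E(R)$ be the distance from $U$ to $\mathcal F$ in $C^0(B_R)$. Then $E(R)=o(R^d)$. Suppose that $E(R)/R^\beta$ is unbounded. Let $R_i\ge1$ maximize
\[
 \frac{E(R)}{R^\beta\bigl(1+(R/i)^{d-\beta}\bigr)}.
\]
Then $R_i\to\infty$, and $E(\lambda R_i)\le\max\{\lambda^\beta,\lambda^d\}E(R_i)$ for $\lambda\ge1/R_i$.

Rescale by $R_i$ and move a nearest member of $\mathcal F$ to $\Gamma$. Subtract $\Gamma$ and divide by $E(R_i)/R_i^d$. We obtain in the limit an entire solution of $Lv=0$, convex in $y$, with
\[
 \operatorname{dist}_{C^0(B_1)}(v,\mathcal T)=1,\qquad
 \operatorname{dist}_{C^0(B_\lambda)}(v,\mathcal T)\le\max\{\lambda^\beta,\lambda^d\}\quad(\lambda>0).
\]
Thus $v=O(|x|^d\log|x|)$ at infinity, and $v$ is a caloric polynomial modulo $\mathcal T$.

Its pure second derivatives in $y$ are caloric polynomials which are nonnegative for $\theta<0$. They are constant, since a nonconstant top homogeneous part would be nonnegative and have zero Gaussian mean. So $v=a\cdot y+q_Q$ modulo $\mathcal T$. Members of $\mathcal T$ are constant on the axis, so letting $\lambda\to0$ gives $a=0$ and $Q=0$. This contradicts the first equality.

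Hence $E(R)\le CR^\beta$. Compare nearest members of $\mathcal F$ at scales $R$ and $2R$. Their tilts differ by $O(R^{\beta-d})$, their translations by $O(R^{\beta-\alpha})$, and their constants by $O(R^\beta)$. Summing over dyadic scales proves the lemma.
\end{proof}

Fix $\sigma>0$ small in terms of $\alpha$, and put $\eta=\sigma/100$. An estimate holds \emph{in $\Sigma$} if, for every $c>0$, it holds on $\{r\ge c|x|^{1-\sigma}\}$ for large $|x|$.

\begin{lemma}\label{lem:iter}
Let $U_1,U_2$ be solutions equal to $\Gamma+O(|x|^{2+\eta})$. Suppose that $w=U_2-U_1=O(|x|^\beta)$ in $\Sigma$, where $0\le\beta\le2+\eta$. Then $w=v+O(|x|^{\beta-\sigma/2})$ in $\Sigma$, where $v$ is a sum of homogeneous solutions of $Lv=0$ of degree at most $\beta$.
\end{lemma}

\begin{proof}
Work on $\{|y|\le R,\ cR^{1-\sigma}\le r\le R\}$. After rescaling by $r$, both solutions are $O(R^{-8\sigma})$-close to $\Gamma$. Their level sets are radial graphs, whose difference solves a uniformly parabolic linear equation. Interior estimates give $|Lw|\le CR^{\beta-2-\sigma}$.

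Solve $Lv_R=0$ on $\{|y|<R,\ 0<r<R\}$. Take parabolic boundary values $w$ where $r\ge cR^{1-\sigma}$, and cut them off below. Then $|v_R|\le CR^\beta$. The barrier $CR^{\beta-2-\sigma}(R^2-r^2)$ gives
\begin{equation}\label{eq:vR}
 |w-v_R|\le CR^{\beta-\sigma}\qquad(r\ge cR^{1-\sigma}).
\end{equation}
By Lemma~\ref{lem:lin}, $|v_R(y,z)-v_R(y',0)|\le CR^{\beta-1}(r+|y-y'|)$ in $B_{R/2}$. Hence $f_R=v_{2R}-v_R$ is $O(R^{\beta-\sigma})$ on all of $B_{R/2}$.

Let $Tf_R$ be its Taylor part of degree at most $\beta-\sigma/2$. With sums over large dyadic $S$, the expression
\[
 v=v_R+\sum_{S\ge R}(f_S-Tf_S)-\sum_{S<R}Tf_S
\]
is independent of $R$. Both sums are $O(R^{\beta-\sigma/2})$ on $B_{R/4}$. Thus $v$ is an entire solution with growth of order $\beta$, and \eqref{eq:vR} gives the conclusion.
\end{proof}

When $U_1=\Gamma$, the estimate \eqref{eq:vR} extends across the axis with error $CR^{\beta-\sigma/4}$. Indeed, apply Lemma~\ref{lem:axis}(2) at scale $R^{1-\sigma}$ with $\Lambda=R^{\sigma/2}$. The argument is local. So for large $R$ and any $U=\mathrm{const}-t_K$,
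\begin{equation}\label{eq:approx}
 |U-\Gamma|\le R^{2+\eta}\text{ on }B_{4R}
 \quad\Longrightarrow\quad
 |U-\Gamma-v_R|\le R^{2-\eta}\text{ on }B_{R/4}.
\end{equation}

Lemmas~\ref{lem:rough} and \ref{lem:iter} now give $U=\Gamma+v+O(|x|^{2-\eta})$ everywhere. Here $v$ is the sum of some $q_Q$, an affine function of $y$, and, when $\alpha\le2$, a term $a'\cdot D\Gamma$. A translation in $z$ removes the last term. This proves \eqref{eq:asy}. Convexity in $y$ gives $Q\ge0$ and
\begin{equation}\label{eq:Dy}
 D_yU=Qy+O(|x|^{1-\eta/2}).
\end{equation}

\section{Uniqueness and existence}\label{s:uniq}

\subsection{The kernel of $Q$}

\begin{lemma}\label{lem:step}
There are $\epsilon_0,C>0$ with the following property. Let $U_1,U_2$ be solutions and let $\Lambda\ge C$. Suppose that $|U_1-\Gamma|\le\epsilon_0$ on $\{r\le2,\ |y|\le\Lambda\}$, and $|U_2-U_1|\le e\le\epsilon_0$ on $\{1\le r\le2,\ |y|\le\Lambda\}$. Then
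\[
 |U_2-U_1|\le e+C\exp(-\Lambda/C)\quad\text{on }\{y=0,\ \tfrac12\le r\le1\}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:axis}(2), $U_2$ is also close to $\Gamma$ for $|y|\le\Lambda/2$. For levels between $\Gamma(1/4)$ and $\Gamma(3/2)$, write the level sets of $U_2$ and $U_1\pm e$ as radial graphs. Their differences are bounded and solve uniformly parabolic linear equations with bounded coefficients. They have a sign at the top level, which is the initial time $t=0$. Compare them with $C\exp(Ct-\Lambda/C)\sum_l\cosh y_l$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:split}]
Let $v\in\ker Q$. By \eqref{eq:Dy}, $U(\cdot+v)-U=O(|x|^{1-\eta/2})$. The only homogeneous solutions of degree less than one are constants. Repeated use of Lemma~\ref{lem:iter} shows that this difference tends to a constant $b(v)$ in $\Sigma$. Hence, for every integer $k$,
\[
 w_k=U(\cdot+kv)-U-kb(v)\longrightarrow0\quad\text{in }\Sigma .
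\]
Apply Lemma~\ref{lem:step}, with $U_1=U$, on the sets $\{\rho\le r\le2\rho,\ |y|\le\rho^{1+\sigma}\}$. Start at a very large dyadic $\rho$ and halve it repeatedly. Each step adds at most $C\rho^d\exp(-\rho^\sigma/C)$ to the bound for $|w_k|$.

These errors are summable. So $|w_k|\le1$ at a fixed scale $\rho_0$ which is independent of $k$. Thus $U$ is affine on one line parallel to $v$. By convexity it is affine, with the same slope, on all such lines.
\end{proof}

\subsection{Uniqueness}

\begin{proposition}\label{prop:uniq}
Two solutions $U_1,U_2$ which satisfy \eqref{eq:asy} and \eqref{eq:split} with the same $(Q,b)$ differ by a translation and a constant.
\end{proposition}

\begin{proof}
\emph{Step 1. The cylindrical region.}
Apply Lemma~\ref{lem:iter} repeatedly to $w=U_2-U_1$. The terms which can appear are $a'\cdot D\Gamma$ (if $\alpha<2$), then $a\cdot y$, then a constant. A translation in $z$ removes the first, with error $O(|x|^{1+\sigma})$. Since $w$ is invariant along $\ker Q$, the vector $a$ lies in the range of $Q$. By \eqref{eq:Dy}, a translation in $y$ removes the second term. After subtracting a constant, $w\to0$ in $\Sigma$.

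Suppose that $\rho$ is large and $\rho^d\ge|y_0|^{2-\eta/2}$. By \eqref{eq:asy} and $d>2$,
\[
 U_1-\Gamma-\tfrac12Q(y_0,y_0)=o(\rho^d)
 \quad\text{on }\{r\le C\rho,\ |y-y_0|\le C\rho^{1+\sigma}\}.
\]
So Lemma~\ref{lem:step} can be iterated around $y_0$, from infinity down to this scale. We obtain
\begin{equation}\label{eq:wide}
 w\to0\quad\text{as }r\to\infty\text{ in }\{r^d\ge|y|^{2-\eta/2}\}.
\end{equation}

\medskip\noindent\emph{Step 2. The tips.}
Restrict to $y\perp\ker Q$, where $Q>0$. The restrictions $u_1,u_2$ satisfy
\begin{equation}\label{eq:quot}
 \Delta u-\frac{D^2u(Du,Du)}{|Du|^2+|b|^2}=(|Du|^2+|b|^2)^{\delta/2}.
\end{equation}
We claim that $w\to0$ at infinity. If $Q=0$, this is \eqref{eq:wide}. Otherwise let $|y_0|=R$ be large, and put
\[
 Z=\{|y-y_0|\le R/2,\ r^d\le(2R)^{2-\eta/2}\},\qquad M=\max_Z|w|=o(R^2).
\]
On any fixed dilate of $Z$, convexity and \eqref{eq:asy} give
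\begin{equation}\label{eq:tip}
 u_1=\tfrac12Q(y,y)+o(R^2),\qquad D_yu_1=Qy+o(R),\qquad z\cdot D_zu_1=o(R^2).
\end{equation}

Let $c_0=(d-2)/2$ and $x_1=(-c_0y_0,0)$. For small $t>0$, set $\lambda=1-t$, $\mu=1+c_0t$, and
\[
 \widetilde u(x)=\mu\lambda^du_1\bigl(x_1+(x-x_1)/\lambda\bigr).
\]
This function solves \eqref{eq:quot} with $|b|$ replaced by $\mu\lambda^\alpha|b|\le|b|$, and with the right side multiplied by $\mu^{1/\alpha}$. Restoring $|b|$ increases the left side, by convexity. It changes the right side by a factor $1+O(t/R^2)$, since $|D\widetilde u|\ge cR$. Hence $\widetilde u$ is a strict subsolution in $Z$. By \eqref{eq:tip},
\[
 u_1-\widetilde u=\mathrm{const}+t\bigl(\tfrac12c_0Q(y-y_0,y-y_0)+o(R^2)\bigr).
\]

Choose $t=CM/R^2$, so that the quadratic term exceeds $2M$ where $|y-y_0|=R/2$. On the rest of $\partial Z$, use \eqref{eq:wide}. The maximum principle gives $u_1-u_2\le o(1)(1+M)$ on $Z\cap\{y=y_0\}$. The same holds with $u_1$ and $u_2$ exchanged. Therefore $N(R)=\sup_{|y|=R}|w|$ satisfies
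\[
 N(R)\le o(1)\Bigl(1+\sup_{[R/2,\,3R/2]}N\Bigr),\qquad N(R)\le CR^2 .
\]
Iterate the first inequality until the radius falls below a large fixed $R_0$. This takes at least $\log_2(R/R_0)$ steps. If it never happens, the second inequality makes the remainder tend to zero. It follows that $N(R)\to0$, which proves the claim.

\medskip\noindent\emph{Step 3. Comparison.}
If $b\ne0$, then $\lambda u_1(x/\lambda)$ is a strict subsolution of \eqref{eq:quot} for $\lambda<1$. If $b=0$, then $u_1-\gamma/(u_1-\min u_1)$ is a strict subsolution on the dense set $\{u_1>\min u_1\}$ for $\gamma>0$. Compare with $u_2$ on large balls, and let $\lambda\uparrow1$ or $\gamma\downarrow0$. Since $w\to0$ at infinity, $u_1\le u_2$. By symmetry, $u_1=u_2$.
\end{proof}

\subsection{Existence}

\begin{proposition}\label{prop:ex}
For every $Q\ge0$ and $b\in\ker Q$, there is an $O(m+1)$-invariant solution satisfying \eqref{eq:asy} and \eqref{eq:split}.
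\end{proposition}

\begin{proof}
\emph{Step 1. Passing to smaller scales.}
Let $u=\mathrm{const}-t_K$ be $O(m+1)$-invariant on $B_R$. Suppose that $u$ is even in $y$, or that $u$ is convex with $|Du(0)|\le|b|$. Let $E(\rho)$ be the distance in $C^0(B_\rho)$ from $u-\Gamma-q_Q$ to the affine functions of $y$. If $E(R)/R^2$ is small, we claim that
\begin{equation}\label{eq:inward}
 E(\rho)\le C\bigl(\rho^2E(R)/R^2+\rho^{2-\eta}\bigr)\qquad(\rho_0\le\rho\le R).
\end{equation}
The constants are uniform for bounded $Q$ and $b$.

We use induction over $\rho_k=16^{-k}R$. If $E(\rho_k)\le\rho_k^2$, either hypothesis bounds the slope of the affine approximation by $C\rho_k$. So \eqref{eq:approx} applies after subtracting a constant. It gives an $O(m+1)$-invariant solution $v_k$ of $Lv_k=0$, within $\rho_k^{2-\eta}$ of $u-\Gamma$ on $B_{\rho_{k+1}}$. By Lemma~\ref{lem:lin}, modulo affine functions of $y$,
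\[
 v_{k+1}-v_k=O(\rho_k^{-\eta}|x|^2),\qquad
 v_0-q_Q=O\bigl((E(R)/R^2+R^{-\eta})|x|^2\bigr).
\]
Summing proves \eqref{eq:inward} at the next scale. For large $\rho_0$ this closes the induction.

\medskip\noindent\emph{Step 2. The case $Q>0$.}
Let $K_\gamma=\{r^2+\gamma Q(y,y)\le1\}$ and $u_\gamma=\Gamma(1)-t_{K_\gamma}$. Comparison with the cylinder gives $u_\gamma\ge\Gamma$. On $\partial K_\gamma$ we have $u_\gamma-\Gamma\le C\gamma|y|^2$. Let $N$ be the supremum of $(u_\gamma-\Gamma)/(\Lambda+|y|)^2$. Lemma~\ref{lem:axis}(1), applied around each $y_0$, gives $N\le C\gamma+C\Lambda^{-1/2}N$. So $N\le C\gamma$ for a large fixed $\Lambda$.

Along a subsequence, $(u_\gamma-\Gamma)/\gamma$ therefore converges in $\{r<1\}$ to a caloric function $v(y,\theta)$ of quadratic growth. Its initial values at $r=1$ are $Q(y,y)/(2m^\alpha)$. This follows from the local barriers
\[
 \Gamma+\gamma\Bigl(\frac{Q(y_0,y_0)}{2m^\alpha}\pm\epsilon\pm C_\epsilon\bigl(|y-y_0|^2+C(1-r)\bigr)\Bigr)
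\]
on $K_\gamma\cap\{r\ge1/2,\ |y-y_0|\le1\}$. Hence $v=m^{-\alpha}q_Q+\mathrm{const}$.

Dilate by the factor $R$ for which $\gamma R^{d-2}=m^\alpha$. Then $E(R/2)=o(R^2)$. Normalize the value at $0$ and let $\gamma\to0$. By \eqref{eq:inward}, the limit is an entire solution satisfying \eqref{eq:asy}.

\medskip\noindent\emph{Step 3. The general case.}
Choose $Q_i>0$ with $Q_i\to Q$, and let $U_i$ be the solutions from Step 2. Translate $U_i$ along the axis so that $U_i-b\cdot y$ has its minimum at $0$, and normalize $U_i(0)=0$. Apply \eqref{eq:inward} with $R\to\infty$. The affine approximations at consecutive scales then have slopes differing by $O(\rho^{1-\eta})$. So \eqref{eq:asy} holds for $U_i$ and $Q_i$, uniformly in $i$. A limit $U$ satisfies \eqref{eq:asy} with $Q$, and $DU(0)=(b,0)$. Its vector in \eqref{eq:split} is therefore $b$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:cyl} and \ref{thm:main}]
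We have proved \eqref{eq:asy} and \eqref{eq:split}, and Propositions~\ref{prop:uniq} and \ref{prop:ex} complete Theorem~\ref{thm:cyl}. In each case of Theorem~\ref{thm:main}, the hypotheses of Proposition~\ref{prop:bd} hold. They follow from Proposition~\ref{prop:R} in case (1), from \cite{A03,S06} in cases (2) and (3), and from the assumption in case (4). So the solution is a sphere, or Theorem~\ref{thm:cyl} applies.
\end{proof}

\end{document}
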